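\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=1.15in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\tail}{Tail}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{ess\,osc}

\begin{document}

\title[Kinetic equations with $p$-growth]{De Giorgi--Nash--Moser theory for kinetic equations\\ with $p$-growth: nonlocal versus local diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

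\begin{abstract}
We study the continuity of bounded weak solutions to kinetic equations whose diffusion in velocity has $p$-growth and measurable coefficients. For diffusions modelled on the fractional $p$-Laplacian we prove local H\"older continuity for all $p\in(1,\infty)$ and $s\in(0,1)$. The source and the velocity tail may be unbounded. For second order diffusions the same statement is false for every $p\neq2$: we construct bounded discontinuous solutions in every dimension if $p<2$, and in dimension at least two if $p>2$. Thus the continuity theorems of DiBenedetto and Chen--DiBenedetto have a kinetic counterpart for nonlocal diffusions, but not for local ones.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the nonlinear De Giorgi--Nash--Moser ({\it DGNM}\,) theory of kinetic equations. For diffusions with $p$-growth, we prove that bounded solutions are H\"older continuous when the diffusion is nonlocal, and that they need not be continuous when it is of second order.

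Let $p\in(1,\infty)$ and $s\in(0,1)$. In a domain $\Omega\subset\R^{1+2n}$ we consider
\begin{equation}\label{eq}
(\partial_t+v\cdot\nabla_x)f=\mathcal L_vf+h,
\end{equation}
where, with $J(a):=|a|^{p-2}a$,
\[
\mathcal L_vf(t,x,v):={\rm p.v.}\int_{\R^n}J\big(f(t,x,w)-f(t,x,v)\big)K(t,x,v,w)\dd w .
\]
The kernel is measurable and symmetric in $(v,w)$, and for some $\Lambda\geq1$
\begin{equation}\label{kernel}
\Lambda^{-1}|v-w|^{-n-sp}\leq K(t,x,v,w)\leq\Lambda|v-w|^{-n-sp}.
\end{equation}
The second order counterpart of \eqref{eq} is
\begin{equation}\label{local}
(\partial_t+v\cdot\nabla_x)f=\dv_v\mathbf a(\nabla_vf),\qquad \mathbf a(\xi):=(M\xi\cdot\xi)^{\frac{p-2}2}M\xi,
\end{equation}
where $M=M(t,x,v)$ is a measurable symmetric matrix with eigenvalues in $[\Lambda^{-1},\Lambda]$.

\subsection{A short account of the DGNM theory}
If nothing depends on $x$, the two equations are parabolic, and their bounded solutions are H\"older continuous for every $p$. For \eqref{local} this is due to DiBenedetto \cite{DiB86} when $p>2$ and to Chen and DiBenedetto \cite{CD88} when $p<2$. For the fractional $p$-Laplacian we refer to Di Castro, Kuusi and Palatucci \cite{DKP16} in the elliptic case and to Liao \cite{Lia24} in the parabolic one.

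The kinetic theory is well developed for $p=2$. For second order diffusions, boundedness was proved in \cite{PP04}, H\"older continuity in \cite{WZ11,GIMV19} and the Harnack inequality in \cite{GIMV19}; nonlinear fluxes with quadratic structure are treated in \cite{GN23}. For nonlocal diffusions, H\"older estimates were obtained by Imbert and Silvestre \cite{IS20} and by Stokols \cite{Sto19}; see also \cite{Loh24}. Here nonlocality has so far appeared as an obstruction. Kassmann and Weidner \cite{KW24} showed that the Harnack inequality fails. Anceschi, Palatucci and Piccinini \cite{APP} then restored it, together with the $L^2$-$L^\infty$ estimate, by adding a Lebesgue norm of the velocity tail in the drift variables $(t,x)$, and found the optimal exponent.

For $p\neq2$, kinetic equations have been considered in \cite{AP23,DNZ26,Nie26}. As far as we know, the available results concern higher integrability and boundedness, and continuity has remained open for both \eqref{eq} and \eqref{local}.

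\subsection{Main results}
The transport operator and the diffusions above are compatible with Galilean changes of variables. Since the equations are not homogeneous in $f$, time and velocity need independent scales. For $z_0=(t_0,x_0,v_0)$ and $\tau,r>0$ we put
\begin{gather*}
U_{\tau,r}(z_0):=\big\{(t,x):\ -\tau<t-t_0<0,\ |x-x_0-(t-t_0)v_0|<\tau r\big\},\\
Q_{\tau,r}(z_0):=U_{\tau,r}(z_0)\times B_r(v_0).
\end{gather*}
The cylinder is {\it intrinsic} for the level $\omega$ if $\tau=\omega^{2-p}r^{sp}$. Exterior velocities are measured by the following function of $(t,x)$:
\[
\tail(f;B_r(v_0)):=r^{sp}\int_{\R^n\setminus B_r(v_0)}\frac{|f(t,x,v)|^{p-1}}{|v-v_0|^{n+sp}}\dd v .
\]
We fix an exponent
\begin{equation}\label{q}
q>1+\frac{n(3+sp)}{sp}.
\end{equation}

\begin{theorem}\label{thm:holder}
Let $n\geq1$, $s\in(0,1)$ and $p\in(1,\infty)$, and assume \eqref{kernel} and \eqref{q}. There exist $\alpha\in(0,1)$ and $c\geq1$, depending only on $n,s,p,q,\Lambda$, with the following property. Let $f$ be a weak solution to \eqref{eq} in $Q=U\times B_R(v_0):=Q_{\omega^{2-p}R^{sp},R}(z_0)$, with $|f|\leq\omega$ in $Q$ and
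\begin{equation}\label{hyp}
\Big(\fint_U\tail(f;B_R(v_0))^q\Big)^{1/q}+R^{sp}\Big(\fint_Q|h|^q\Big)^{1/q}\leq\omega^{p-1}.
\end{equation}
Then
\[
\osc_{Q_{\omega^{2-p}\varrho^{sp},\varrho}(z_0)}f\leq c\,\omega\Big(\frac\varrho R\Big)^\alpha\qquad\text{for all }0<\varrho\leq R.
\]
In particular, every locally bounded weak solution whose source and tail are locally $q$-summable has a locally H\"older continuous representative.
\end{theorem}

The parabolic proofs use the fact that a lower bound on a portion of a ball persists in time in that ball. Transport destroys this property: the set where $f$ is large may miss all the trajectories that reach the point under consideration.

We rely instead on a comparison of two time scales. Suppose that, at some $(t,x)$, the solution is of size one on a set of velocities of positive measure. Long jumps then raise its small values at unit rate, at all nearby velocities, so the level $\ell$ is reached in time $\ell$. On the other hand, a lower bound $\ell$ in a velocity ball of radius $r$ survives along the trajectories for a time $\ell^{2-p}r^{sp}$. Since $p>1$, the second time is much longer than the first when $\ell$ is small. Velocity averaging provides a small region of the $(t,x)$ space where the feeding takes place at most points. We carry the resulting lower bound to the given position along a thin tube, and then repeat the argument to reach the given velocity.

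The gain of integrability comes from Serre's compensated integrability \cite{Ser18}. It needs no fundamental solution and works in the same way for all $p$ and $s$. The use of long jumps in the energy estimate goes back to Caffarelli, Chan and Vasseur \cite{CCV11}. Alternating transport and spreading in velocity is also the scheme behind the lower bounds of Henderson, Snelson and Tarfulea \cite{HST20} for the Boltzmann equation.

\medskip
Without long jumps the conclusion itself fails.

\begin{theorem}\label{thm:counter}
Let $1<p<2$ and $n\geq1$, or let $p>2$ and $n\geq2$. There exist $\Lambda=\Lambda(p)$, a measurable symmetric matrix $M$ with eigenvalues in $[\Lambda^{-1},\Lambda]$, and a function $0\leq f\leq1$ with $\nabla_vf\in L^p$ which solves \eqref{local} in the sense of distributions in a neighborhood of the origin, such that
\[
\osc_{\mathcal O}f\geq\frac12\qquad\text{for every small neighborhood $\mathcal O$ of the origin.}
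\]
\end{theorem}

In both ranges we find an explicit nonnegative solution, defined in part of the phase space, whose values near the origin range from zero to infinity. Its truncation and a reflected copy serve as barriers, and they force a jump in a solution lying between them. The mechanisms differ. For $p<2$, a region where $f$ is nearly constant is focused by the transport onto one position, and the jump occurs in velocity. For $p>2$, the diffusion degenerates at a strict extremum in $v$, and the jump occurs in position.

\begin{rem}
Letting $R\to\infty$ in Theorem \ref{thm:holder} shows that bounded solutions to \eqref{eq} in $(-\infty,0)\times\R^{2n}$ with $h=0$ are constant.
\end{rem}

\begin{rem}
Local boundedness is an assumption in Theorem \ref{thm:holder}, as in the parabolic results quoted above. We do not claim that \eqref{q} is optimal; for $p=2$ it is more restrictive than the thresholds for boundedness in \cite{APP}. Theorem \ref{thm:counter} concerns measurable coefficients. It leaves open the continuity for \eqref{local} when $M$ is the identity, and when $n=1$ and $p>2$.
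\end{rem}

\subsection*{Outline of the paper}
Section \ref{sec:prel} contains the weak formulation and the auxiliary results. In Section \ref{sec:lower} we prove the energy estimate, the De Giorgi lemma and the propagation of lower bounds. Theorem \ref{thm:holder} is proved in Section \ref{sec:holder}, and Theorem \ref{thm:counter} in Section \ref{sec:counter}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and weak solutions}
We write $\T:=\partial_t+v\cdot\nabla_x$. The letter $c$ stands for constants, at least one, which depend only on the {\it data} $n,s,p,q,\Lambda$, and $a\approx b$ means $c^{-1}b\leq a\leq cb$. Pointwise inequalities hold almost everywhere. For fixed $(t,x)$ we set
\begin{gather*}
[\phi]^p_B:=\iint_{B\times B}\frac{|\phi(v)-\phi(w)|^p}{|v-w|^{n+sp}}\dd v\dd w,\\
\E(f,\phi):=\frac12\iint_{\R^n\times\R^n}J\big(f(v)-f(w)\big)\big(\phi(v)-\phi(w)\big)K\dd v\dd w .
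\end{gather*}

\begin{defn}
Let $\Omega=U\times\Omega_v$ be open and $h\in L^1_{\rm loc}(\Omega)$. A measurable function $f$ on $U\times\R^n$ is a locally bounded weak solution to \eqref{eq} in $\Omega$ if $f\in L^\infty_{\rm loc}(\Omega)\cap L^p_{\rm loc}(U;W^{s,p}_{\rm loc}(\Omega_v))$, the integral $\int|f|^{p-1}(1+|v|)^{-n-sp}\dd v$ belongs to $L^1_{\rm loc}(U)$, and
\[
-\iiint f\,\T\phi+\iint\E(f,\phi)\dd x\dd t=\iiint h\phi\qquad\text{for all }\phi\in C_c^\infty(\Omega).
\]
\end{defn}

We denote by $g_\eps$ the convolution of $g$ with an even nonnegative mollifier in the variables $(t,x)$ only. This operation commutes with $\T$.

\begin{lemma}\label{lem:chain}
Let $f$ be as above, let $\Phi'$ be Lipschitz, and let $\phi$ be Lipschitz with compact support in $\Omega$. Then
\[
-\iiint\Phi(f)\,\T\phi+\iint\E\big(f,\Phi'(f)\phi\big)\dd x\dd t=\iiint h\,\Phi'(f)\phi .
\]
\end{lemma}

\begin{proof}
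By density, $\psi^\eps:=(\Phi'(f_\eps)\phi)_\eps$ is an admissible test function. We have
\[
-\iiint f\,\T\psi^\eps=\iiint\T f_\eps\,\Phi'(f_\eps)\phi=-\iiint\Phi(f_\eps)\,\T\phi.
\]
The functions $\psi^\eps$ are supported in a fixed compact set, are bounded in $L^\infty$ and in $L^p_{t,x}W^{s,p}_v$, and converge in measure to $\Phi'(f)\phi$. We pass to the limit by weak convergence in the local part of $\E$ and by dominated convergence in all other terms.
\end{proof}

\subsection{Auxiliary results}
Serre \cite[Theorem 2.3]{Ser18} proved the following. If $\mathbb A$ is a bounded, compactly supported field of symmetric positive semidefinite matrices on $\R^{1+n}$, and its row-wise divergence is a finite measure, then
\begin{equation}\label{serre}
\iint(\det\mathbb A)^{1/n}\leq c\,\|{\rm Div}\,\mathbb A\|_{\mathcal M}^{1+1/n}.
\end{equation}
We use it in the following form.

\begin{lemma}\label{lem:serre}
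Let $0\leq g\leq1$ have compact support in $\R^{1+2n}$, and let $\mathbb A:=\int(1,v)\otimes(1,v)\,g\dd v$. Then
\[
\iint\Big(\int g\dd v\Big)^{1+3/n}\dd x\dd t\leq c\,\|{\rm Div}\,\mathbb A\|_{\mathcal M}^{1+1/n}.
\]
\end{lemma}

\begin{proof}
Where $\rho:=\int g\dd v>0$, we have $\det\mathbb A=\rho^{n+1}\det\Sigma$, with $\Sigma$ the covariance matrix of $g/\rho$. By Chebyshev's inequality, half of the mass of $g$ lies in an ellipsoid of volume at most $c(\det\Sigma)^{1/2}$. As $g\leq1$, this gives $\rho^2\leq c\det\Sigma$. Hence $\rho^{n+3}\leq c\det\mathbb A$, and \eqref{serre} applies.
\end{proof}

Next we state a consequence of the averaging theorem of DiPerna, Lions and Meyer \cite{DLM91}.

\begin{lemma}\label{lem:avg}
Let $1<\gamma\leq2$ and $\varphi\in C_c^\infty(\R^n)$. There are $\sigma=\sigma(\gamma,n)>0$ and $C=C(\gamma,n,\varphi)$ such that the following holds. If $g,G_0,\dots,G_n\in L^\gamma(\R^{1+2n})$ and $\T g=G_0+\sum_{j\geq1}\partial_{v_j}G_j$, then $\bar g:=\int g\varphi\dd v$ satisfies
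\[
\|\bar g(\cdot+y)-\bar g\|_{L^\gamma(\R^{1+n})}\leq C|y|^\sigma\Big(\|g\|_{L^\gamma}+\sum_{j\geq0}\|G_j\|_{L^\gamma}\Big)\qquad\text{for }y\in\R^{1+n},\ |y|\leq1.
\]
\end{lemma}

Finally, if $\phi\geq0$ vanishes outside $B_1$ and $N:=|\{\phi>0\}|>0$, then
\begin{equation}\label{FK}
N^{-sp/n}\int\phi^p\dd v\leq c\,[\phi]^p_{B_2}.
\end{equation}
Indeed, for $v\in B_1$ the integral of $|v-w|^{-n-sp}$ over $w\in B_2\cap\{\phi=0\}$ is at least $c^{-1}N^{-sp/n}$. To see this, use the ball of measure $2N$ centered at $v$ if $N\leq|B_1|/2$, and $B_2\setminus B_1$ otherwise.

\section{Local lower bounds}\label{sec:lower}

Let $\Q:=(-2,0)\times B_2\times B_2$. We denote by $\mathcal S_\eta$ the class of weak solutions in $\Q$, for any kernel satisfying \eqref{kernel}, such that $0\leq f\leq1$ in $\Q$ and
\[
\|H\|_{L^q((-2,0)\times B_2)}+\|h\|_{L^q(\Q)}\leq\eta,\qquad H(t,x):=\int_{\R^n\setminus B_2}\frac{\dist(f(t,x,v),[0,1])^{p-1}}{|v|^{n+sp}}\dd v .
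\]
This class is invariant under $f\mapsto1-f$. The effect of long jumps on the level $\ell$ is measured by
\[
F_\ell(t,x):=\int_{B_2}\big(f(t,x,v)-\ell\big)_+^{p-1}\dd v .
\]

In this section $f\in\mathcal S_\eta$, and the parameters $\ell,\tau,r,v_0$ satisfy
\begin{equation}\label{par}
0<\ell\leq1,\qquad0<\tau\leq\tfrac12,\qquad B_r(v_0)\subset B_1.
\end{equation}
We put $z_0:=(0,0,v_0)$. The map $\Psi(t,x,v):=(\tau t,\tau tv_0+\tau rx,v_0+rv)$ sends $\Q$ into itself and $Q_{1,1}(0)$ onto $Q_{\tau,r}(z_0)$. We define
\[
\tilde f:=\frac{f\circ\Psi}\ell,\qquad\tilde F:=F_\ell\circ\Psi,\qquad b:=\frac\tau\ell\,(H+|h|)\circ\Psi,\qquad\kappa:=\tau\ell^{p-2}r^{-sp}.
\]
The cylinder $Q_{\tau,r}(z_0)$ is intrinsic for $\ell$ exactly when $\kappa=1$. Moreover,
\begin{equation}\label{bsmall}
\|b\|_{L^q(\Q)}\leq c\,\eta\,\tau\ell^{-1}(\tau^{1+n}r^{2n})^{-1/q}.
\end{equation}
By saying that {\it $\eta$ is small} we mean that it lies below a threshold depending only on the data and on $\ell,\tau,r$. By \eqref{bsmall}, this makes $\|b\|_{L^q(\Q)}$ smaller than any prescribed constant.

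\subsection{The energy estimate}
We need the Caccioppoli inequality before integration in $(t,x)$. The algebraic part of the argument is as in \cite{DKP16}.

\begin{lemma}\label{lem:energy}
Let $k\in[\frac12,1]$ and $u:=(k-\tilde f)_+$. Let $\zeta:\Q\to[0,1]$ be Lipschitz, with $\zeta=0$ for $|v|\geq1$ and $|\nabla_v\zeta|\leq L$, where $L\geq1$. Set $N(t,x):=|\{v:u\zeta>0\}|$. Then, in the sense of distributions in $(-2,0)\times B_2$,
\begin{equation}\label{energy}
\begin{aligned}
\dv_{t,x}\int(1,v)\,u^2\zeta^p\dd v&+\frac\kappa c\,[u\zeta]^p_{B_2}+\frac{\tau\tilde F}{c\,\ell}\int u\zeta^p\dd v\\
&\leq\int u^2\,\T(\zeta^p)\dd v+c\,\kappa L^pN+c\int b\,u\zeta^p\dd v .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We work in the original variables, keeping the names $u,\zeta,N$. Thus $u=g_+$ with $g:=k\ell-f$, we have $u\leq\ell$ for $v\in B_2$, and $|\nabla_v\zeta|\leq L/r$. We apply Lemma \ref{lem:chain} with $\Phi(f)=u^2$ and $\phi=\psi(t,x)\zeta^p$, for arbitrary $\psi$. This gives
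\begin{equation}\label{ident}
\dv_{t,x}\int(1,v)u^2\zeta^p\dd v+2\E(g,u\zeta^p)=\int u^2\,\T(\zeta^p)\dd v-2\int h\,u\zeta^p\dd v .
\end{equation}
We estimate $\E(g,u\zeta^p)$ from below for fixed $(t,x)$. Put
\[
I(v,w):=J\big(g(v)-g(w)\big)\big((u\zeta^p)(v)-(u\zeta^p)(w)\big).
\]

Let first $v,w\in B_2$, with $g(v)\geq g(w)$. If $g(v)\leq0$, then $I=0$. If $g(v)>0\geq g(w)$, then
\[
I\geq\tfrac12\big|(u\zeta)(v)-(u\zeta)(w)\big|^p+\tfrac12\,g_-(w)^{p-1}(u\zeta^p)(v).
\]
If $g(w)>0$, we use that for $a_1\geq a_2\geq0$ and $\zeta_1,\zeta_2\geq0$
\[
(a_1-a_2)^{p-1}(a_1\zeta_1^p-a_2\zeta_2^p)\geq\tfrac12(a_1-a_2)^p\max\{\zeta_1,\zeta_2\}^p-c\,a_1^p|\zeta_1-\zeta_2|^p .
\]
This is clear if $\zeta_1\geq\zeta_2$. Otherwise it follows from Young's inequality, since $a_1\zeta_1^p-a_2\zeta_2^p\geq(a_1-a_2)\zeta_2^p-p\,a_1\zeta_2^{p-1}(\zeta_2-\zeta_1)$. Hence in this case
\[
I\geq c^{-1}\big|(u\zeta)(v)-(u\zeta)(w)\big|^p-c\,\ell^p|\zeta(v)-\zeta(w)|^p.
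\]
The last term is nonzero only if $u\zeta>0$ at $v$ or at $w$. Its integral against $K$ is therefore at most $c\,\ell^pL^pr^{-sp}N$.

Let now $(u\zeta)(v)>0$ and $w\notin B_2$. Then $K\approx|w|^{-n-sp}$ and $I\geq-c\,(\ell^{p-1}+f_-(w)^{p-1})(u\zeta^p)(v)$.

Since $g_-\geq(f-\ell)_+$, since $K\geq c^{-1}$ for $v,w\in B_2$, and since $r\leq1$, we obtain
\[
\E(g,u\zeta^p)\geq c^{-1}[u\zeta]^p_{B_2}+c^{-1}F_\ell\int u\zeta^p\dd v-c\,\ell^pL^pr^{-sp}N-c\,H\int u\zeta^p\dd v .
\]
We insert this into \eqref{ident}, restrict the seminorm to $B_{2r}(v_0)\subset B_2$, change variables by $\Psi$, and multiply by $\tau\ell^{-2}r^{-n}$.
\end{proof}

\subsection{Gain of integrability and the De Giorgi lemma}
From now on
\[
k_i=\varrho_i:=\tfrac12+2^{-i-1},\qquad u_i:=(k_i-\tilde f)_+,\qquad i\geq0.
\]
Note that $u_i\geq2^{-i-2}$ on $\{\tilde f<k_{i+1}\}$.

\begin{lemma}\label{lem:DG}
There exists $\nu>0$, depending only on the data, such that the following holds. Assume \eqref{par}, that $\kappa=1$, and that $\eta$ is small. If
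\[
|\{f<\ell\}\cap Q_{\tau,r}(z_0)|\leq\nu\,|Q_{\tau,r}(z_0)|,
\]
then $f\geq\ell/2$ in $Q_{\tau/2,r/2}(z_0)$.
\end{lemma}

\begin{proof}
We may assume $\|b\|_{L^q(\Q)}\leq1$. Let $P_i:=(-\varrho_i,0)\times B_{\varrho_i}\times B_{\varrho_i}$, and set
\[
N_i(t,x):=|\{v:(t,x,v)\in P_i,\ \tilde f<k_i\}|,\qquad\mu_i:=\iint N_i,\qquad E_i:=\mu_i^{1-1/q}.
\]
Take $\zeta=\chi(t)\zeta_i$. Here $0\leq\zeta_i\leq1$ equals one in $P_{i+1}$, vanishes in $\Q\setminus P_i$, and satisfies $|\nabla\zeta_i|\leq c2^i$. The function $0\leq\chi\leq1$ is nonincreasing and vanishes near $t=0$. As $\chi'\leq0$, the right-hand side of \eqref{energy}, with $u=u_i$, is at most a function $R_i\geq0$ with $\iint R_i\leq c\,2^{ip}E_i$, uniformly in $\chi$.

The field $X_0:=\int(1,v)u_i^2\zeta^p\dd v$ has compact support. We integrate \eqref{energy}, use \eqref{FK}, and let $\chi\uparrow1$. This gives
\begin{equation}\label{DG1}
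\iint_{\{N_i>0\}}N_i^{-sp/n}N_{i+1}\leq c^{i+1}E_i .
\end{equation}

Moreover, $R_i-\dv X_0$ is a nonnegative measure with total mass $\iint R_i$. Hence $\|\dv X_0\|_{\mathcal M}\leq c\,2^{ip}E_i$. The same argument applies with $\zeta\,((2+v_j)/3)^{1/p}$ in place of $\zeta$. It gives the same bound for
\[
X_j:=\int(1,v)\,\frac{2+v_j}3\,u_i^2\zeta^p\dd v,\qquad j=1,\dots,n.
\]
The rows of the tensor associated with $g=u_i^2\zeta^p$ in Lemma \ref{lem:serre} are $X_0$ and $3X_j-2X_0$. Applying that lemma and letting $\chi\uparrow1$, we get
\begin{equation}\label{DG2}
\iint N_{i+1}^{1+3/n}\leq c^{i+1}E_i^{1+1/n}.
\end{equation}

Let $\vartheta>0$. We use \eqref{DG2} where $N_{i+1}>\vartheta$, and \eqref{DG1} with index $i+1$ elsewhere. This yields
\[
\mu_{i+2}\leq c^{i+1}\big(\vartheta^{-3/n}E_i^{1+1/n}+\vartheta^{sp/n}E_i\big).
\]
The choice $\vartheta=E_i^{1/(3+sp)}$ leads to
\[
\mu_{i+2}\leq c^{i+1}\mu_i^{\beta},\qquad\beta:=\Big(1-\frac1q\Big)\Big(1+\frac{sp}{n(3+sp)}\Big).
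\]
Condition \eqref{q} says precisely that $\beta>1$. Thus $\mu_{2i}\to0$ if $\mu_0\leq c\nu$ is small enough. Hence $\tilde f\geq\frac12$ in $(-\frac12,0)\times B_{1/2}\times B_{1/2}$, which contains $Q_{1/2,1/2}(0)$.
\end{proof}

\subsection{Propagation of lower bounds along a tube}
We now combine the effect of long jumps with transport. It is important that the time interval $I$ below may be arbitrarily short.

\begin{prop}\label{prop:tube}
There exist $\kappa_0,\eps_0,\theta\in(0,1)$, depending only on the data, such that the following holds. Assume \eqref{par}, that $\kappa=\kappa_0$, and that $\eta$ is small. Let $I\subset(-\tau,-\tau/2)$ be an interval, let $A>0$, and set
\[
S:=\{(t,x):\ t\in I,\ |x-tv_0|<2\tau r\}.
\]
If
\[
|S\cap\{F_\ell<A\}|\leq\eps_0|S|\qquad\text{and}\qquad\ell\leq\eps_0A|I|,
\]
then $f\geq\ell/4$ in $Q_{\tau/4,\theta r}(z_0)$.
\end{prop}

\begin{proof}
We may assume $\|b\|_{L^1(\Q)}\leq\eps_0$. For $t\in(-1,0)$ let
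\[
m_i(t):=|\{(x,v):\ |x-tv|<\varrho_i,\ |v|<\varrho_i,\ \tilde f(t,x,v)<k_i\}|.
\]
Take $\zeta_i:=\varphi_i(x-tv)\varphi_i(v)$, where $\varphi_i$ is a standard cut-off between $B_{\varrho_{i+1}}$ and $B_{\varrho_i}$. Then $\T\zeta_i=0$, $|\nabla_v\zeta_i|\leq c2^i$, and $\zeta_i$ has compact support in $\{|x|<2\}$. We integrate \eqref{energy} in $x$ and then in time. For almost all $-1<t_1<t_2<0$,
\begin{equation}\label{tube}
\begin{aligned}
\iint u_i^2\zeta_i^p(t_2)+\frac\tau{c\,\ell}\int_{t_1}^{t_2}\!\!\iint\tilde F\,u_i\zeta_i^p
\leq m_i(t_1)+c\,2^{ip}\kappa\int_{t_1}^{t_2}m_i(t)\dd t+c\,\eps_0 .
\end{aligned}
\end{equation}

{\it Step 1 - A time at which the sublevel set is small.}
Let $\tilde I:=\tau^{-1}I$. In the new variables $S$ becomes $\tilde I\times B_2$. For $i=0$ the right-hand side of \eqref{tube} is at most $c$. Distinguishing the points $(t,x)$ where $\tilde F\geq A$ from the others, we find
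\[
\int_{\tilde I}m_1(t)\dd t\leq\frac{c\,\ell}{\tau A}+c\,\eps_0|\tilde I|\leq c\,\eps_0|\tilde I|.
\]
So we can choose $t_1\in\tilde I$ with $m_1(t_1)\leq c\eps_0$, such that \eqref{tube} holds for all $i$ and almost all $t_2>t_1$.

{\it Step 2 - Persistence.}
Let $Y_i$ be the essential supremum of $m_i$ over $(t_1,0)$. By \eqref{tube}, $Y_{i+1}\leq c^{i+1}(\eps_0+\kappa Y_i)$ for $i\geq1$. Fix the least integer $j>2n/(sp)$. Since $Y_1\leq c$, iterating $j$ times gives
\begin{equation}\label{persist}
Y_{j+1}\leq c\,(\eps_0+\kappa^j).
\end{equation}

{\it Step 3 - Conclusion.}
Put $\theta:=\frac12(2^{1-p}\kappa)^{1/(sp)}$, and take $\kappa$ so small that $2\theta\leq\frac12$. The cylinder $Q':=Q_{\tau/2,2\theta r}(z_0)$ is intrinsic for the level $\ell/2$. In the new variables it is $(-\frac12,0)\times B_\theta\times B_{2\theta}$. On this set $t>t_1$, $|x-tv|<\frac12$ and $|v|<\frac12$. Thus \eqref{persist} implies
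\[
\frac{|\{f<\ell/2\}\cap Q'|}{|Q'|}\leq c\,\kappa^{-2n/(sp)}(\eps_0+\kappa^j).
\]
We choose first $\kappa=\kappa_0$ and then $\eps_0$ so that the right-hand side is at most $\nu$. Lemma \ref{lem:DG}, applied in $Q'$ at the level $\ell/2$, gives the claim.
\end{proof}

\section{H\"older continuity}\label{sec:holder}

\subsection{Reduction of the oscillation}

\begin{prop}\label{prop:osc}
There exist $\eta,\lambda\in(0,\frac12]$, depending only on the data, such that every $f\in\mathcal S_\eta$ satisfies either $f\geq\lambda$ or $f\leq1-\lambda$ in $(-\lambda,0)\times B_\lambda\times B_\lambda$.
\end{prop}

\begin{proof}
We shall use the results of Section \ref{sec:lower} for three triples $(\ell,\tau,r)$, all determined by the data. At the end, $\eta$ is chosen small for each of them.

\medskip
{\it Step 1 - A cube where the velocity average is almost constant.}
Let $\tau\leq\frac12$, to be fixed in Step 2, and take $\ell=r=1$ and $v_0=0$. Then $\tilde f(t,x,v)=f(\tau t,\tau x,v)$ and $\kappa=\tau$. We may assume $\|b\|_{L^q(\Q)}\leq1$. Let $\mathcal K:=[-\frac32,-\frac14]\times\overline{B_1}$. We use \eqref{energy} with $k=1$ and a compactly supported $\zeta$ equal to one on $\mathcal K\times B_{3/4}$. It gives
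\[
\tau\iint_{\mathcal K}[\tilde f]^p_{B_{3/4}}\dd x\dd t\leq c.
\]
For $\phi\in W^{1,p}_0(B_{1/2})$, H\"older's inequality yields
\[
|\E(f,\phi)|\leq c\,\big([f]^{p-1}_{B_{3/4}}+1+H\big)\|\phi\|_{W^{1,p}}.
\]
Let $\gamma:=\min\{2,p/(p-1)\}$, so that $\gamma<q$. The last two estimates and the equation show that $\T\tilde f$ is bounded in $L^\gamma(\mathcal K;W^{-1,\gamma}(B_{1/2}))$, {\it uniformly in $\tau$}.

Fix a smooth probability density $\varphi$ supported in $B_{1/4}$, and let $\bar f:=\int\tilde f\varphi\dd v$. With $a:=1/(4\sqrt n)$, consider the cube $\mathcal C_0:=(-\frac34,-\frac34+a)\times(0,a)^n$. We apply Lemma \ref{lem:avg} to the product of $\tilde f$ with a fixed cut-off equal to one on $\mathcal C_0\times B_{1/4}$. If $\mathcal C_0$ is divided into equal cubes of side $\delta$, it follows that one of them, $\mathcal C$, satisfies
\[
\fint_{\mathcal C}\Big|\bar f-\fint_{\mathcal C}\bar f\,\Big|\leq c\,\delta^\sigma.
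\]
Replacing $f$ by $1-f$ if necessary, we may assume $\fint_{\mathcal C}\bar f\geq\frac12$. Then the set $Z:=\mathcal C\cap\{\bar f<\frac14\}$ has measure at most $c\,\delta^{1+n+\sigma}$. At the other points of $\mathcal C$ we have $|\{v\in B_{1/4}:\tilde f\geq\frac18\}|\geq c^{-1}$. Hence there is $A_1>0$, depending only on the data, such that
\begin{equation}\label{fed}
F_\ell(\tau t,\tau x)\geq A_1\qquad\text{for }(t,x)\in\mathcal C\setminus Z\text{ and }\ell\leq\tfrac1{16}.
\end{equation}

\medskip
{\it Step 2 - Reaching the position $x=0$.}
Let $(t_*,x_*)$ be the center of $\mathcal C$ and $v_*:=x_*/t_*$, so that $|v_*|\leq\frac12$. Let $\tilde I$ be the interval of length $\delta/4$ centered at $t_*$. For $r\leq\delta/16$ and $w\in B_{\delta/8}(v_*)$, the set
\[
S(w):=\{(t,x):\ t\in\tilde I,\ |x-tw|<2r\}
\]
is contained in $\mathcal C$. Since $|t|\geq\frac12$ on $\mathcal C$, Fubini's theorem gives $\int_{B_{\delta/8}(v_*)}|S(w)\cap Z|\dd w\leq c\,r^n|Z|$. So for each such $r$ there is $v_1\in B_{\delta/8}(v_*)$ with
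\[
|S(v_1)\cap Z|\leq c\,\delta^\sigma|S(v_1)|.
\]
The constant here depends neither on $r$ nor on $\tau$. We fix $\delta$ so that $c\,\delta^\sigma\leq\eps_0$.

Now define
\[
\ell_1:=\tfrac14\eps_0A_1\delta\,\tau,\qquad r_1^{sp}:=\frac{\tau\ell_1^{p-2}}{\kappa_0}=\frac{(\eps_0A_1\delta/4)^{p-2}}{\kappa_0}\,\tau^{p-1}.
\]
Because $p>1$, both $\ell_1$ and $r_1$ tend to zero with $\tau$. We fix $\tau=\tau_1$ so that $\ell_1\leq\frac1{16}$ and $r_1\leq\delta/16$, and choose $v_1$ for $r=r_1$. By \eqref{fed}, Proposition \ref{prop:tube} applies with $v_0=v_1$, $I=\tau_1\tilde I$ and $A=A_1$. It gives
\begin{equation}\label{first}
f\geq\ell_1/4\qquad\text{in }Q_{\tau_1/4,\theta r_1}(0,0,v_1).
\end{equation}

\medskip
{\it Step 3 - Reaching the velocity $v=0$.}
Let $\tau_2\leq\theta r_1\tau_1/8$. The cylinder in \eqref{first} contains $(-\tau_2,0)\times B_{\tau_2}\times B_{\theta r_1}(v_1)$. Therefore
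\[
F_\ell\geq A_2:=(\ell_1/8)^{p-1}|B_{\theta r_1}|\qquad\text{in }(-\tau_2,0)\times B_{\tau_2},\quad\text{for }\ell\leq\ell_1/8 .
\]
Define $\ell_2:=\eps_0A_2\tau_2/2$ and $r_2^{sp}:=\tau_2\ell_2^{p-2}/\kappa_0$. As before, we can fix $\tau_2$ so small that $\ell_2\leq\ell_1/8$ and $r_2\leq\frac12$. We apply Proposition \ref{prop:tube} with $v_0=0$, $I=(-\tau_2,-\tau_2/2)$ and $A=A_2$. It gives $f\geq\ell_2/4$ in $Q_{\tau_2/4,\theta r_2}(0)$, and the statement follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:holder}}
We iterate with intrinsic scaling \cite{DiB86}. The tail is kept small by taking the H\"older exponent small, as in \cite{Sil06}. Put $N_s:=n(2+sp)+sp$. By \eqref{q},
\[
\beta:=sp-N_s/q>0.
\]

Let $\eta,\lambda$ be given by Proposition \ref{prop:osc}. Let $r\leq\lambda/2$ satisfy $2^{|p-2|}r^{sp}\leq\lambda/2$, let $\vartheta\in[1-\lambda,1)$, and set $\tau:=\vartheta^{2-p}r^{sp}$. Then $r^{2sp}\leq\tau\leq\lambda/2$ and $\tau\approx r^{sp}$. Given $f\in\mathcal S_\eta$, define
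\[
f'(t,x,v):=\vartheta^{-1}\big(f(\tau t,\tau rx,rv)-\mu\big),
\]
where $\mu:=1-\vartheta$ if the first alternative of Proposition \ref{prop:osc} holds, and $\mu:=0$ otherwise. Then $0\leq f'\leq1$ in $\Q$. Moreover, $f'$ solves \eqref{eq} with a kernel satisfying \eqref{kernel} and with source $h'=\tau\vartheta^{-1}h(\tau t,\tau rx,rv)$.

We have $\dist(f',[0,1])\leq2\big(\dist(f,[0,1])+1-\vartheta\big)$ at corresponding points, and $\dist(f,[0,1])=0$ for velocities in $B_2$. So the tail of $f'$ satisfies
\[
H'(t,x)\leq c\,(1-\vartheta)^{p-1}+c\,r^{sp}H(\tau t,\tau rx).
\]
A change of variables now gives
\[
\|H'\|_{L^q}+\|h'\|_{L^q}\leq c\,(1-\vartheta)^{p-1}+c\,r^\beta\eta .
\]
We fix first $r$ small and then $\vartheta$ close to one, so that the right-hand side is at most $\eta$. Then $f'\in\mathcal S_\eta$, and the construction can be repeated. Thus the oscillation of $f$ in $Q_{\tau^j,r^j}(0)$ is at most $\vartheta^j$, for all $j\geq0$. This cylinder contains $Q_{\varrho^{sp},\varrho}(0)$ when $\varrho\leq r^{2j}$. Hence there is $\alpha\in(0,1)$ such that
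\begin{equation}\label{decay}
\osc_{Q_{\varrho^{sp},\varrho}(0)}f\leq c\,\varrho^\alpha\qquad\text{for all }f\in\mathcal S_\eta,\ 0<\varrho\leq1.
\end{equation}

Let now $f$ be as in the theorem. By a Galilean translation and a scaling we may assume $z_0=0$ and $R=\omega=1$. For small $r_0$ put $\tau_0:=2^{2-p}r_0^{sp}$ and
\[
f_0(t,x,v):=\tfrac12\big(1+f(\tau_0t,\tau_0r_0x,r_0v)\big).
\]
This function solves an equation of the same type in $\Q$, and $0\leq f_0\leq1$ for $|v|<1/r_0$. By \eqref{hyp}, the $L^q$ norms of its tail and of its source are at most $c\,r_0^\beta$. So $f_0\in\mathcal S_\eta$ for some $r_0$ depending only on the data, and \eqref{decay} gives the oscillation estimate.

For the last assertion, take $\omega$ to be a large multiple of $1+\sup|f|$, the supremum being over a neighborhood of a given compact set. The velocities near $v_0$ then contribute at most $\omega^{p-1}/2$ to \eqref{hyp}. The remaining contributions are $O(R^\beta)$. Thus \eqref{hyp} holds with the same $\omega$ and $R$ at all points $z_0$ near the compact set. Two points at small Euclidean distance $d$ lie in a common intrinsic cylinder whose radius is bounded by a constant times a fixed positive power of $d$. The H\"older continuity follows. \hfill$\Box$

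\section{On the failure of continuity for local diffusions}\label{sec:counter}

This section is devoted to Theorem \ref{thm:counter}. We take $x\in\R$ and $v\in\R^d$, where $d=1$ if $p<2$ and $d=2$ if $p>2$, and $\T=\partial_t+v_1\partial_x$. The examples extend to any $n\geq d$: one sets $x=x_1$, lets $f$ be independent of the other variables, and completes $M$ by an identity block. All constants now depend only on $p$.

\subsection{Two explicit solutions}

\begin{lemma}\label{lem:sing}
Let $1<p<2$, $m:=1/(2-p)$ and $G:=\{t<0,\ v>0\}$. There are a measurable $M\approx1$ and a locally Lipschitz solution $D$ to \eqref{local} in $G$ such that
\[
D\approx\frac{(|t|v+|x|)^m}{v^{3m-1}},\qquad|\partial_vD|\leq c\,\frac Dv .
\]
\end{lemma}

\begin{proof}
Let $k:=2m-1$. Then $m>1$, $k>1$, $m(p-1)=m-1$ and $(k+1)(p-1)=k-1$. We put $\xi:=x/(|t|v)$ and
\[
D:=|t|^mv^{-k}\,\Gamma(\xi),\qquad
\Gamma(\xi):=\begin{cases}(1+2\xi)^m&\text{if }\xi\geq0,\\ (1+3m|\xi|)^{-k}+(|\xi|-2)_+^m&\text{if }\xi<0.\end{cases}
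\]
The function $\Gamma$ is locally Lipschitz and $\Gamma\approx(1+|\xi|)^m$. Differentiation gives
\begin{align*}
\partial_vD&=-|t|^mv^{-k-1}P(\xi),&P&:=k\Gamma+\xi\Gamma',\\
\T D&=|t|^{m-1}v^{-k}R(\xi),&R&:=(1+\xi)\Gamma'-m\Gamma.
\end{align*}
For $\xi<0$, with $y:=3m|\xi|$, we have
\[
P=k(1+y)^{-k-1}+k(|\xi|-2)_+^m+m|\xi|(|\xi|-2)_+^{m-1}.
\]
Together with the obvious bound for $\xi>0$, this shows that $P\approx(1+|\xi|)^m$. The two estimates in the statement follow.

Next, the substitution $v'=v/\theta$ yields
\begin{equation}\label{flux}
\int_v^\infty\T D(t,x,v')\dd v'=|t|^{m-1}v^{1-k}\,\Pi(\xi),\qquad\Pi(\xi):=\int_0^1\theta^{k-2}R(\theta\xi)\dd\theta .
\end{equation}
We claim that $\Pi\approx(1+|\xi|)^{m-1}$. For $\xi>0$ this is clear, since $R=m(1+2\xi)^{m-1}$. For $\xi<0$ we have $R=R_1+m(|\xi|-2)_+^{m-1}$, where $R_1$ is bounded and
\[
R_1=\frac{k(3m-y)}{(1+y)^{k+1}}-\frac m{(1+y)^k}\geq\frac{3mk}{(1+y)^{k+1}}-\frac{3m-1}{(1+y)^k}.
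\]
The substitution $\theta\mapsto\theta/(1+y\theta)$ shows that
\[
\int_0^1\frac{\theta^{k-2}\dd\theta}{(1+y\theta)^k}=\frac{(1+y)^{1-k}}{k-1},\qquad\int_0^1\frac{\theta^{k-2}\dd\theta}{(1+y\theta)^{k+1}}\geq\frac{(1+y)^{1-k}}{k(k-1)}.
\]
So the contribution of $R_1$ to $\Pi$ is bounded, and it is at least $(1+y)^{1-k}/(k-1)>0$. The other contribution is nonnegative, is at most $c|\xi|^{m-1}$, and is comparable to $|\xi|^{m-1}$ for $|\xi|\geq4$. This proves the claim.

Define $M$ by $M^{p/2}:=\Pi(\xi)/P(\xi)^{p-1}$. Then $M\approx1$ and $\mathbf a(\partial_vD)=-|t|^{m-1}v^{1-k}\Pi(\xi)$. By \eqref{flux}, the derivative of this function in $v$ is $\T D$.
\end{proof}

\begin{lemma}\label{lem:deg}
Let $p>2$, $m:=1/(p-2)$ and $G:=\{x>0\}$. There are a uniformly elliptic symmetric matrix $M=M(v/|v|)$ and a $C^1$ solution $D$ to \eqref{local} in $G$ such that
\[
D\approx\frac{|v|^{3m+1}}{x^m},\qquad|\nabla_vD|\leq c\,\frac D{|v|}.
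\]
\end{lemma}

\begin{proof}
Let $\beta:=3m+1$. Then $m(p-1)=m+1$ and $(\beta-1)(p-1)=\beta+2$. In $\R^2\setminus\{0\}$ we use the coordinates
\[
v=\varrho\,\gamma(\phi),\qquad\gamma(\phi):=\big(\cos\phi-\tfrac12,\ \sin\phi\big),\qquad\varrho>0.
\]
Their Jacobian is $\varrho\,j(\phi)$, with $j:=1-\frac12\cos\phi$. Put $W:=\varrho^\beta$ and $D:=x^{-m}W$. The two estimates are clear, and $D$ is a solution provided that
\begin{equation}\label{profile}
\dv_v\mathbf a(\nabla W)=-m\,v_1W .
\end{equation}

Consider the $C^1$ vector field
\[
Z:=\frac{\varrho^{\beta+2}}{j}\big(c_0\gamma+\Upsilon\gamma'\big),\qquad c_0:=\frac{3m}{4(\beta+3)},\qquad\Upsilon(\phi):=m\Big(\frac18\sin2\phi-\frac54\sin\phi\Big).
\]
We have $(\beta+3)c_0+\Upsilon'=m(\frac12-\cos\phi)\,j$. Therefore
\[
\dv Z=\frac{\varrho^{\beta+1}}j\big((\beta+3)c_0+\Upsilon'\big)=-m\,v_1W.
\]
Moreover, with $\xi:=\nabla W$,
\[
Z\cdot\xi=\beta c_0\,\varrho^{2\beta+1}/j>0\qquad\text{for }v\neq0.
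\]
Hence the matrix
\[
M:=(Z\cdot\xi)^{\frac{2-p}p}\Big(\frac{Z\otimes Z}{Z\cdot\xi}+\frac{Z\cdot\xi}{|\xi|^4}\,\xi^\perp\otimes\xi^\perp\Big)
\]
is symmetric, positive definite and continuous in $\R^2\setminus\{0\}$. The bracket is homogeneous of degree $3$ and the prefactor of degree $-3$, so $M$ is uniformly elliptic. Finally, $M\xi=(Z\cdot\xi)^{(2-p)/p}Z$, whence $\mathbf a(\xi)=Z$. This is \eqref{profile}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}
Let $G,M,D$ be given by Lemma \ref{lem:sing} if $p<2$, and by Lemma \ref{lem:deg} if $p>2$. The reflection $\mathcal R(t,x,v):=(t,-x,-v)$ commutes with $\T$, and $G\cap\mathcal RG=\emptyset$. We extend $M$ by $M\circ\mathcal R$ on $\mathcal RG$ and by the identity elsewhere. Let $g:=1$ on $G$, $g:=0$ on $\mathcal RG$, and $g:=\frac12$ elsewhere.

We regard $(t,x)\in(-2,2)^2$ as a point of the torus $\mathbb T:=(\R/4\mathbb Z)^2$. Let $E$ be the complement in $\mathbb T$ of $[-\frac12,\frac12]^2$, let $B$ be the unit ball of $\R^d$, and let
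\[
V:=L^p(\mathbb T;W^{1,p}(B)).
\]
In both cases $W^{1,p}(B)\subset L^2(B)$. For $\Theta>0$ define $\mathcal A:V\to V'$ by
\[
\langle\mathcal Af,\phi\rangle:=\int_{\mathbb T\times B}\mathbf a(\nabla_vf)\cdot\nabla_v\phi+\Theta\int_{E\times B}J(f-g)\phi+\Theta\int_{\mathbb T\times\partial B}J(f-g)\phi .
\]
This operator is bounded, continuous and monotone. It is coercive, by the Poincar\'e inequality with a boundary term.

\medskip
{\it Step 1 - Existence.}
There is $f\in V$ such that
\begin{equation}\label{pen}
-\int_{\mathbb T\times B}f\,\T\phi+\langle\mathcal Af,\phi\rangle=0\qquad\text{for all }\phi\in C^1(\mathbb T;W^{1,p}(B)).
\end{equation}
This follows from the monotonicity method \cite{Lio69}. Take increasing finite dimensional spaces of smooth functions whose union is dense in $C^1(\mathbb T;W^{1,p}(B))$. Since $\int\phi\,\T\phi=0$, coercivity and Brouwer's theorem give Galerkin solutions $f_j$. They satisfy $\langle\mathcal Af_j,f_j\rangle=0$ and are bounded in $V$. Along a subsequence, $f_j\rightharpoonup f$ and $\mathcal Af_j\rightharpoonup\Xi$, and \eqref{pen} holds with $\Xi$ in place of $\mathcal Af$. Testing with $(f_\eps)_\eps$ and letting $\eps\to0$ gives $\langle\Xi,f\rangle=0=\lim\langle\mathcal Af_j,f_j\rangle$. By Minty's argument, $\Xi=\mathcal Af$.

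In particular, $f$ solves \eqref{local} in $(-\frac12,\frac12)^2\times B$. Since $g\circ\mathcal R=1-g$, the function $1-f\circ\mathcal R$ also solves \eqref{pen}.

\medskip
{\it Step 2 - A subsolution.}
Let $\psi(t,x):=2(\max\{|t|,|x|\}-\frac12)_+$. We set $y:=\frac34-D-\psi$ in $G$, and
\[
u:=y_+\quad\text{in }G,\qquad u:=0\quad\text{outside }G.
\]
This function vanishes when $\max\{|t|,|x|\}\geq1$. If $p<2$, on $\{u>0\}$ we have $v\geq c^{-1}|t|^{1/p}$ and $|\partial_vu|\leq c/v$. If $p>2$, on $\{u>0\}$ we have $|v|\leq c\,x^{1/(p+1)}$ and $|\nabla_vu|\leq c\,x^{-1/(p+1)}$. In both cases $u\in V$.

We claim that, for large $\Theta$,
\begin{equation}\label{sub}
-\int_{\mathbb T\times B}u\,\T\phi+\langle\mathcal Au,\phi\rangle\leq0\qquad\text{for all }0\leq\phi\in C^1(\mathbb T;W^{1,p}(B)).
\end{equation}
By density we may take $\phi$ smooth. If $p<2$, let $\chi=\chi(t)$ decrease linearly from $1$ to $0$ on $(-2\delta,-\delta)$. If $p>2$, let $\chi=\chi(x)$ increase linearly from $0$ to $1$ on $(\delta,2\delta)$. Then $\chi u$ is supported away from $\partial G$.

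In $G$ we have $\T y-\dv_v\mathbf a(\nabla_vy)=-\T\psi$. For $v\in B$, the right-hand side is bounded and vanishes outside $E$. Also, $|\nabla_vy|\leq c$ at the points where $|v|=1$ and $y>0$. We multiply the equation by $\chi\phi\min\{y_+/\eps,1\}$ and integrate by parts. We then discard the nonnegative term containing $\mathbf a(\nabla_vy)\cdot\nabla_vy$ and let $\eps\to0$. The result is
\[
-\int u\,\T(\chi\phi)+\int\chi\,\mathbf a(\nabla_vu)\cdot\nabla_v\phi\leq c\int_{G\cap(E\times B)}\phi+c\int_{G\cap(\mathbb T\times\partial B)}\phi .
\]
If $p<2$, the term $-\int u\phi\,\T\chi$ is nonnegative. If $p>2$, it tends to zero with $\delta$, because $u$ is supported in $\{|v|\leq c\,x^{1/(p+1)}\}$. So the inequality holds with $\chi$ replaced by $1$. Finally, $J(u-g)\leq-4^{1-p}$ in $G$, and $J(u-g)\leq0$ elsewhere. This proves \eqref{sub} for $\Theta\geq4^{p-1}c$.

\medskip
{\it Step 3 - Comparison.}
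Let $w:=u-f$. We subtract \eqref{pen} from \eqref{sub} and take $\phi=((w_\eps)_+)_\eps$. The transport term equals $\int(w_\eps)_+\T w_\eps=0$. Letting $\eps\to0$, we obtain
\[
\langle\mathcal Au-\mathcal Af,w_+\rangle\leq0.
\]
Since $\mathbf a$ and $J$ are strictly monotone, $\nabla_vw_+=0$ in $\mathbb T\times B$ and $w_+=0$ on $\mathbb T\times\partial B$. Hence $f\geq u$. The same argument applies to $1-f\circ\mathcal R$, so that
\[
0\leq u\leq f\leq1-u\circ\mathcal R\leq1 .
\]
Near the origin this gives $f\geq\frac34-D$ in $G$ and $f\leq\frac14+D\circ\mathcal R$ in $\mathcal RG$.

If $p<2$, then $D\to0$ as $(t,x)\to0$, locally uniformly for $v>0$. If $p>2$, then $D\to0$ as $v\to0$, locally uniformly for $x>0$. In either case, every neighborhood of the origin contains open subsets of $G$ on which $D$ is arbitrarily small. The essential oscillation of $f$ in that neighborhood is therefore at least $\frac12$. \hfill$\Box$

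\end{document}
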